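\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\def\i{\mathrm{i}}
\def\d{\,\mathrm{d}}
\def\C{\mathcal{C}}
\def\R{\mathbb{R}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[Exponential ergodicity and explosion]{Exponential ergodicity and
explosion for Ginzburg-Landau equation with complex-valued space-time white
noise on two-dimensional torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Complex Ginzburg-Landau equation; space-time white noise;
exponential ergodicity; explosion; stable self-similar solution}

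\begin{abstract}
We study the renormalized complex Ginzburg-Landau equation on $\mathbb T^2$
with dissipation $\mu>0$ and a damping nonlinearity of degree $2m+1$. For all
values of the parameters, either the solution is global and converges to
equilibrium exponentially fast in total variation, uniformly in the initial
data, or it explodes almost surely. The first alternative holds if
$\mu\ge(m-1)/\sqrt{2m-1}$. It also holds for every $\mu>0$ if the nonlinear
coefficient lies in an explicit sector, which contains all defocusing
coefficients. The second alternative occurs for suitable focusing coefficients
when $1\ll\mu\ll\sqrt m$. Thus the dissipation needed for ergodicity is exactly
of order $\sqrt m$. The main tool for explosion is a stable self-similar
solution, which we construct without computer assistance.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the long-time behaviour of the Wick-renormalized equation
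\begin{equation}\label{SCGL}
\begin{cases}
\partial_tu=((\i+\mu)\Delta-1)u-\nu|u|^{2m}u+\tau u+\xi,
 & t>0,\ x\in\mathbb T^2,\\
u(0,\cdot)=u_0\in\C^{-\alpha_0}.
\end{cases}
\end{equation}
Throughout, $\mathbb T^2=(\R/2\pi\mathbb Z)^2$, $m\ge1$ is an integer, $\mu>0$,
$\nu,\tau\in\mathbb C$, $\Re\nu>0$, $0<\alpha_0<\frac2{2m+1}$, and $\xi$ is a
complex-valued space-time white noise.

Chen, Chen and Liu \cite[Theorem 1.4]{CCL} proved that \eqref{SCGL} has a
unique invariant probability measure if $\mu$ exceeds a threshold $\mu_0$
depending on $m$. They left the rate of convergence open. Both $\mu\Delta u$
and $-\nu|u|^{2m}u$ dissipate the $L^2$ norm, so one would like to have
exponential ergodicity for all $\mu>0$ and all $\Re\nu>0$. We show that
explosion is the only obstruction to this statement, and that explosion does
occur.

\subsection{Main results}

Let $T^*$ be the maximal existence time of $u$, and put $u(t)=\dagger$ for
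$t\ge T^*$. Let $S_t(x,\cdot)$ be the law of $u(t)$ on
$\C^{-\alpha_0}\cup\{\dagger\}$ when $u_0=x$. We prove three things.
\begin{enumerate}
\item A dichotomy between exponential ergodicity and explosion, valid for all
parameters.
\item Global well-posedness, and hence exponential ergodicity, in an explicit
region.
\item Almost sure explosion in another region.
\end{enumerate}

\begin{theorem}[Dichotomy]\label{thm:dich}
For each $t>0$, the measures $S_t(x,\cdot)$, $x\in\C^{-\alpha_0}$, are mutually
equivalent. Exactly one of the following holds, with some constants $C,c>0$.
\begin{itemize}
\item[(E)] For every initial datum, $T^*=\infty$ almost surely. There is a
unique invariant probability measure $\eta$ on $\C^{-\alpha_0}$, and
$\sup_x\|S_t(x,\cdot)-\eta\|_{\rm TV}\le Ce^{-ct}$ for all $t\ge0$.
\item[(X)] We have $\sup_{u_0}\mathrm P(T^*>t)\le Ce^{-ct}$ for all $t\ge0$. In
particular, there is no invariant probability measure on $\C^{-\alpha_0}$.
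\end{itemize}
\end{theorem}

\begin{theorem}[Exponential ergodicity]\label{thm:erg}
Alternative {\rm(E)} holds under either of the conditions
\begin{gather}
\mu\ge\frac{m-1}{\sqrt{2m-1}},\label{cond1}\\
\mu\Re\nu+\Im\nu>-\frac{\sqrt{2m+1}}{m+1}\,|\nu|\sqrt{1+\mu^2}.\label{cond2}
\end{gather}
In particular, it holds for every $\mu>0$ if $m=1$ or if $\Im\nu\ge0$.
\end{theorem}

\begin{theorem}[Explosion]\label{thm:expl}
There is an absolute constant $\epsilon_0>0$ such that alternative {\rm(X)}
holds, for every $\tau$, whenever
\begin{equation}\label{cond3}
\epsilon_0^{-1}\le\mu\le\sqrt{\epsilon_0m},\qquad \Im\nu<0,\qquad
0<\mu\Re\nu\le\epsilon_0|\Im\nu|.
\end{equation}
\end{theorem}

The last two theorems give the size of the best possible threshold.

\begin{corollary}
Let $\mu_c(m)$ be the infimum of all $\mu_0\ge0$ such that \eqref{SCGL} has a
unique invariant probability measure for all $\mu>\mu_0$, $\Re\nu>0$ and
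$\tau\in\mathbb C$. For $m\ge\epsilon_0^{-3}$,
\[
\sqrt{\epsilon_0m}\le\mu_c(m)\le\frac{m-1}{\sqrt{2m-1}}.
\]
\end{corollary}

\begin{remark}
We do not locate the exact boundary between {\rm(E)} and {\rm(X)}, and we do not
compute $\epsilon_0$. For small $m\ge2$, for instance, we do not know whether
{\rm(X)} occurs. Nothing is claimed about weak continuations after time $T^*$.
\end{remark}

\subsection{Existing results in literature}

Local solutions are constructed by the method of Da Prato and Debussche
\cite{DD}. For $m=1$, Matsuda \cite{Ma} proved global well-posedness and the
strong Feller property for all $\mu>0$. As reported in \cite{CCL}, he also
suggested that his support theorem and the method of Tsatsoulis and Weber
\cite{TW} might give exponential ergodicity in that case. For $m>1$, global
well-posedness for all initial data was known under the condition
$\mu>\frac{2m-1}{2\sqrt{2m}}$; see Trenberth \cite{Tr}, \cite{CCL}, and Robert
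and Zine \cite{RZ}, who treat compact surfaces. This condition is more
restrictive than \eqref{cond1}. Trenberth also treated the case
$\nu\in\R_+(\mu+\i)$, where a Gibbs measure is available. That case is contained
in \eqref{cond2}.

The $L^p$ and $H^1$ energy inequalities behind \eqref{cond1} and \eqref{cond2}
belong to the deterministic theory of Doering, Gibbon and Levermore \cite{DGL}
and of Ginibre and Velo \cite{GV}. We turn them into Liouville theorems and then
apply the doubling argument of Pol\'a\v cik, Quittner and Souplet \cite{PQS}.
The principle that a priori bounds for a subcritical singular equation follow by
scaling from the noiseless equation is developed by Chevyrev and Gubinelli
\cite{CG}. Our coupling is a coupling by change of measure in the sense of
\cite{ATW}. Related shifts of the noise are used for singular equations by
Hairer and Mattingly \cite{HM}.

For the deterministic equation with $\Re\nu<0$, stable blow-up is proved in
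\cite{MZ,CHNW}. There it is driven by the nonlinear ODE, and this mechanism is
absent when $\Re\nu>0$. For $\Re\nu\ge0$, Plech\'a\v c and \v Sver\'ak \cite{PS}
found self-similar singularities numerically and studied their stability. Dahne
and Figueras \cite{DF} gave computer-assisted existence proofs for specific
parameters; see also \cite{DS}. A large power is used in \cite{OAI} to obtain
stable blow-up for a defocusing Schr\"odinger equation in dimension twelve. We
know of no earlier proof of stable blow-up for the Ginzburg-Landau equation with
$\Re\nu>0$.

We obtain such a solution by perturbing from the large-$m$ limit system
\begin{equation}\label{limit}
\partial_tp=\Delta p-\Delta q,\qquad\partial_tq=\Delta q+e^p.
\end{equation}
Its linearization preserves positivity of Laguerre coefficients, in analogy with
the Fourier positivity used in \cite{MS}. The sign-change argument for its
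profile is modelled on the work of Yamazato \cite{Y} on infinitely divisible
densities.

Section \ref{sec:pre} recalls the local theory and contains two lemmas on
rescaled solutions. Section \ref{sec:gwp} proves the global bounds, and Section
\ref{sec:erg} proves Theorems \ref{thm:dich} and \ref{thm:erg}. The stable
self-similar solution is constructed in Section \ref{sec:ss} and used in Section
\ref{sec:expl} to prove Theorem \ref{thm:expl}. Three elementary computations
are deferred to Appendix \ref{app}.

\section{Preliminary: local solutions and rescaling}\label{sec:pre}

Put $a=\mu+\i$, $A=a\Delta-1$ and $P_t=e^{tA}$. Fix $\alpha,\beta,\gamma$ with
\[
0<\alpha<\alpha_0\wedge\frac1{6m^2},\qquad\beta=2\alpha,\qquad
\frac{\alpha_0+\beta}2<\gamma<\frac1{2m+1}.
\]
We use the standard heat kernel estimates in Besov spaces and the bounds
\begin{equation}\label{besov}
\|fg\|_{\C^{-\alpha}}\lesssim\|f\|_{\C^\beta}\|g\|_{\C^{-\alpha}},\qquad
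\Big|\int fg\Big|\lesssim
\big(\|f\|_{L^1}^{1-\alpha}\|\nabla f\|_{L^1}^\alpha+\|f\|_{L^1}\big)
\|g\|_{\C^{-\alpha}};
\end{equation}
see \cite[Section 2]{CCL}.

Let $Z$ be the stationary solution of $\partial_tZ=AZ+\xi$, and let $Z^{:k,l:}$
be its Wick products. They are continuous in time with values in $\C^{-\alpha}$,
and
\[
K_t:=1+\max_{k\le m+1,\,l\le m}\ \sup_{0\le s\le t}
\|Z^{:k,l:}(s)\|_{\C^{-\alpha}}
\]
has all moments \cite[Theorem 3.3]{CCL}. They are limits of complex Hermite
polynomials of the Fourier truncations of $Z$
\cite[Lemma 3.6 and Proposition 3.7]{CCL}. Hence, for a shift
$g\in C([0,T];\C^{5/4})$,
\begin{equation}\label{binom}
(Z+g)^{:k,l:}=\sum_{i,j}\binom ki\binom ljg^i\bar g^jZ^{:k-i,l-j:}.
\end{equation}
The solution of \eqref{SCGL} is $u=Z+v$, where $v$ is the mild solution of
\begin{equation}\label{rem}
\begin{gathered}
\partial_tv=Av+\Psi(v),\qquad v(0)=u_0-Z(0),\\
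\Psi(v)=-\nu\sum_{i,j}\binom{m+1}i\binom mjv^i\bar v^jZ^{:m+1-i,m-j:}+\tau(v+Z).
\end{gathered}
\end{equation}
In \cite{CCL} the linear process starts from zero. By the binomial formula, the
two conventions give the same $u$.

The contraction argument of \cite[Theorem 4.2]{CCL} shows the following. If
$\|v(0)\|_{\C^{-\alpha_0}}$ and $K_T$ are bounded by a constant, and $T$ is small
in terms of that constant, then \eqref{rem} has a unique solution on $[0,T]$,
with a corresponding bound on $\sup_{t\le T}t^\gamma\|v(t)\|_{\C^\beta}$. The
argument uses only that $\Psi$ is a polynomial of degree $2m+1$ with bounded
scalar leading coefficients, whose other coefficients are bounded in
$\C^{-\alpha}$. Thus $v\in C((0,T^*);\C^\beta)$, and
$\|v(t)\|_{\C^{-\alpha_0}}$ is unbounded as $t\uparrow T^*$ if $T^*<\infty$.
The pathwise restart identity \cite[Lemma 5.1]{CCL} expresses $u(t)$ through
$u(s)$ and the noise on $[s,t]$. Hence $(S_t)$ is a Markov semigroup, with
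$\dagger$ absorbing.

Large solutions will be compared with solutions of
\begin{equation}\label{det}
\partial_tU=a\Delta U-\nu|U|^{2m}U\qquad\text{on }\R^2.
\end{equation}
We call a bounded function $V$ on $[0,T]\times\R^2$ an \emph{$e$-solution} if,
for all $t\in[0,T]$,
\[
\Big\|V(t)-e^{ta\Delta}V(0)+\nu\int_0^te^{(t-s)a\Delta}(|V|^{2m}V)(s)\d s
\Big\|_{L^\infty}\le e.
\]

\begin{lemma}\label{lem:scale}
Let $R,T\ge1$ and $T'\le T$. Suppose that $v\in C(J;\C^\beta)$ solves the
equation in \eqref{rem} on $J=[t_0,t_0+T'\ell^2]$, that
$|v|\le R\ell^{-1/m}$ there, and that $e:=K_{\max J}\,\ell^{1/(2m)}\le1$. Then,
for every $x_0$,
\[
V(t,y)=\ell^{1/m}v(t_0+\ell^2t,x_0+\ell y)
\]
is a $Ce$-solution on $[0,T']$, where $C$ depends only on $R$, $T$ and the fixed
parameters.
\end{lemma}

\begin{proof}
Write $\partial_tv=a\Delta v-\nu|v|^{2m}v+\Phi$, where $\Phi$ has degree at most
$2m$ in $v$. Put $N(t)=1+\ell^{1/m+\beta}\|v(t_0+\ell^2t)\|_{\C^\beta}$. By
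\eqref{besov},
$\|\Phi(t_0+\ell^2t)\|_{\C^{-\alpha}}\lesssim K_{\max J}\ell^{-2-\beta}N(t)$.
Since $\alpha+\beta\le\frac1{2m}$, Duhamel's formula gives
\[
N(t)\lesssim t^{-\beta/2}+e\int_0^t(t-s)^{-(\alpha+\beta)/2}N(s)\d s.
\]
Gronwall's inequality yields $N(t)\lesssim t^{-\beta/2}$. The contribution of
$\Phi$ to $V(t)$ in $L^\infty$ is therefore
$\lesssim e\int_0^t(t-s)^{-\alpha/2}N(s)\d s\lesssim e$.
\end{proof}

\begin{lemma}\label{lem:local}
If $V,V'$ are $e$-solutions bounded by $R$ on an interval of length at most $T$,
then for all $t$ and $y_0$,
\[
|V-V'|(t,y_0)\le C(R,T)\Big(e+\sup_y\exp(-|y-y_0|)\,|V-V'|(0,y)\Big).
\]
\end{lemma}

\begin{proof}
The kernel of $e^{ta\Delta}$ has Gaussian decay. So this operator is bounded for
the norm $\sup_y\exp(-|y-y_0|)|f(y)|$, uniformly in $t\le T$ and $y_0$. Apply
Gronwall's inequality in that norm.
\end{proof}

\section{Global well-posedness}\label{sec:gwp}

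\subsection{A Liouville theorem}

\begin{proposition}\label{prop:liou}
Under \eqref{cond1} or \eqref{cond2}, every bounded solution of \eqref{det} on
$(-\infty,0]\times\R^2$ vanishes.
\end{proposition}

\begin{proof}
Such a solution is smooth. Write $\bar U\nabla U=X+\i Y$ with $X,Y$ real. For an
integer $p\ge1$,
\begin{equation}\label{XY}
\nabla(|U|^{2p-2}\bar U)\cdot\nabla U
=|U|^{2p-4}\big((2p-1)|X|^2+|Y|^2+2\i(p-1)X\cdot Y\big).
\end{equation}
Let $\chi(t,y)=\chi_0(t/R^2,y/R)$, where $0\le\chi_0\le1$ is smooth, equals $1$
on $[-1,0]\times B_1$, and vanishes outside $[-4,0]\times B_2$.

\textbf{Step 1.} Assume \eqref{cond1}, and put $Y'=Y-\frac{m-1}\mu X$. For
$p=m$, the real part of $a$ times \eqref{XY} is
\[
|U|^{2m-4}\Big(\mu|Y'|^2+\Big(\mu(2m-1)-\frac{(m-1)^2}\mu\Big)|X|^2\Big)
\ge\mu|U|^{2m-4}|Y'|^2.
\]
Test \eqref{det} with $\chi^4|U|^{2m-2}\bar U$ and take real parts. The spatial
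cutoff produces the term
\[
|U|^{2m-2}\nabla\chi^4\cdot\Big(\Big(\mu-\frac{m-1}\mu\Big)X-Y'\Big).
\]
The part with $Y'$ is absorbed by the preceding lower bound. The part with $X$
is integrated by parts, using $2m|U|^{2m-2}X=\nabla|U|^{2m}$. We get
\[
\iint\chi^4|U|^{4m}\lesssim R^{-2}\iint_{\{\chi<1\}}\chi^2|U|^{2m}
\lesssim\Big(\iint_{\{\chi<1\}}\chi^4|U|^{4m}\Big)^{1/2}.
\]
First, this shows $U\in L^{4m}((-\infty,0]\times\R^2)$. Then the right side
tends to zero as $R\to\infty$, so $U=0$.

\textbf{Step 2.} Assume \eqref{cond2}. Define $\omega\in(0,\pi/2)$ by
$\cos\omega=\frac{\sqrt{2m+1}}{m+1}$, and put
$\Gamma=\{z:|\arg z|\le\frac\pi2-\omega\}$. We claim that for some $\kappa>0$,
\begin{equation}\label{kappa}
\kappa a+\bar\nu=w_1+w_2,\qquad w_1\in\Gamma,\qquad
|w_2|<2\sqrt{\kappa\mu\Re\nu}.
\end{equation}
If $\Im\nu>0$, take $\kappa=\Im\nu$. If $\bar\nu\in\Gamma$, take $\kappa$ small,
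and if $a\in\Gamma$, take $\kappa$ large. In the remaining case,
$\theta=\arg a$ and $\varphi=\arg\bar\nu$ lie in
$(\frac\pi2-\omega,\frac\pi2)$, and
\[
\operatorname{dist}(\kappa a+\bar\nu,\Gamma)
=-\kappa|a|\cos(\theta+\omega)-|\nu|\cos(\varphi+\omega).
\]
Choose $\kappa$ so that the two terms are equal. Then \eqref{kappa} reduces to
\[
0<\cos\theta\cos\varphi-\cos(\theta+\omega)\cos(\varphi+\omega)
=\sin\omega\,\sin(\theta+\varphi+\omega).
\]
This holds because \eqref{cond2} says $\theta+\varphi<\pi-\omega$.

Put $D=-\Delta U$, $N=|U|^{2m}U$ and
$E=\frac12|\nabla U|^2+\frac\kappa{2m+2}|U|^{2m+2}$. Up to terms containing
derivatives of $\chi$, the time derivative of $\int\chi^6E$ is
\[
-\int\chi^6\Big(\mu|D|^2+\kappa\Re\nu\,|N|^2
+\Re\big((w_1+w_2)\bar ND\big)\Big).
\]
The term with $w_2$ is absorbed by \eqref{kappa}. By \eqref{XY} with $p=m+1$, we
have $|\arg(\nabla\bar N\cdot\nabla U)|\le\omega$. So the term with $w_1$ has the
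good sign after an integration by parts. Estimating the cutoff terms, and
integrating $\chi^4|\nabla U|^2$ by parts, we obtain
\[
\iint\chi^6(|D|^2+|N|^2)\lesssim
\iint\big(R^{-4}\chi^2|U|^2+R^{-2}\chi^4|U|^{2m+2}\big).
\]
Young's inequality now gives
$\iint\chi^6|U|^{4m+2}\lesssim R^{-4-2/m}R^4$. Let $R\to\infty$.
\end{proof}

\subsection{A priori estimates}

\begin{proposition}\label{prop:apriori}
Under \eqref{cond1} or \eqref{cond2}, there is a deterministic constant $C$,
independent of $u_0$, such that
\[
\|v(t)\|_{L^\infty}\le C\big(t^{-1/(2m)}+K_t^2\big),\qquad0<t<T^*.
\]
In particular, $T^*=\infty$.
\end{proposition}

\begin{proof}
Put $\ell(s)=\|v(s)\|_{L^\infty}^{-m}$. If the estimate fails, then for every
$n\ge3$ there are a noise path, a solution and a time $t$ with
$\ell(t)\le n^{-1}(\sqrt t\wedge K_t^{-2m})$.

Start from $s=t$. Whenever some $s'\in[s-n\ell(s)^2,s]$ has
$\ell(s')<\ell(s)/2$, replace $s$ by $s'$. The total displacement is at most
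$\frac43n\ell(t)^2\le t/2$. Since $\ell$ is bounded below on $[t/2,t]$, the
procedure stops.

Rescale $v$ as in Lemma \ref{lem:scale}, with scale $\ell(s)$, around the final
time $s$ and a maximum point of $|v(s)|$. This gives functions $V_n$ on
$[-n,0]\times\R^2$ with $|V_n|\le2^{1/m}$ and $|V_n(0,0)|=1$. Since
$K_t\ell(s)^{1/(2m)}\le n^{-1/(2m)}$, they are $o(1)$-solutions on each fixed
interval $[-T,0]$. By the smoothing of $e^{ta\Delta}$, they are equicontinuous on
$[1-T,0]\times\R^2$ up to an error $o(1)$. A subsequence therefore converges
locally uniformly to a bounded solution $U$ of \eqref{det} on
$(-\infty,0]\times\R^2$ with $|U(0,0)|=1$. This contradicts Proposition
\ref{prop:liou}.
\end{proof}

\section{Ergodicity}\label{sec:erg}

In this section the parameters are arbitrary, and $B_R$ denotes the ball of
radius $R$ in $\C^{-\alpha_0}$.

\subsection{Return to bounded sets}

\begin{lemma}\label{lem:return}
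We have
$\sup_x\int_1^2S_t(x,\C^{-\alpha_0}\setminus B_R)\d t\lesssim R^{-2}$.
\end{lemma}

\begin{proof}
This is the $L^2$ case of the energy estimate in \cite[Section 4.2]{CCL}, and we
recall the proof. On $(0,T^*)$, the function $v$ is continuous in $\C^{3/2}$ and
$\partial_tv$ is continuous in $H^{-1}$. So we may test \eqref{rem} with
$\bar v$. Put $E=1+\|\nabla v\|_{L^2}^2+\|v\|_{L^{2m+2}}^{2m+2}$. For a monomial
$F$ in $v,\bar v$ of degree at most $2m+1$, the H\"older and Sobolev inequalities
give
\[
\|F\|_{L^1}\lesssim E^{\frac{2m+1}{2m+2}},\qquad
\|\nabla F\|_{L^1}\lesssim E^{\frac{2m+1}2}.
\]
By \eqref{besov}, every lower order term is $\lesssim K_2E^\theta$ for $t\le2$,
where $\theta=\frac{(2m+1)(1+\alpha m)}{2m+2}<1$. Hence
\[
\frac{\mathrm d}{\mathrm dt}\|v\|_{L^2}^2+cE\le CK_2^{1/(1-\theta)}.
\]
Since $E\gtrsim\|v\|_{L^2}^{2m+2}$, comparison with an ODE bounds
$\|v(1)\|_{L^2}^2$ by $CK_2^{1/(1-\theta)}$ on $\{T^*>1\}$, for all initial data.
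Integration gives the same bound for
$\int_1^2\mathbf 1_{t<T^*}\|v\|_{H^1}^2\d t$. We conclude by the embedding
$H^1\subset\C^{-\alpha_0}$, the moment bounds for $K_2$, and Markov's
inequality.
\end{proof}

\subsection{Coupling in finite time}

\begin{lemma}\label{lem:couple}
Let $R,K\ge1$. For every sufficiently small $T\in(0,1]$ there is $C<\infty$ such
that
\begin{equation}\label{harnack}
S_TF(x)\le\mathrm P(K_1>K)+C\,(S_TF(y))^{1/2}
\end{equation}
for all $x,y\in B_R$ and all measurable
$F:\C^{-\alpha_0}\cup\{\dagger\}\to[0,1]$.
\end{lemma}

\begin{proof}
Put $\chi(t)=1-t/T$ and $\sigma=T\wedge\inf\{t\ge0:K_t>K\}$. Let $u=Z+v$ start
from $x$, and consider
\[
\partial_tw=Aw+\chi^{-1}\big(\Psi(v+\chi w)-\Psi(v)\big),\qquad w(0)=y-x.
\]
The nonlinearity is a polynomial of degree $2m+1$ in $v,w$ and their conjugates,
and only nonnegative powers of $\chi\in[0,1]$ occur in it. By the local theory,
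if $T$ is small in terms of $R$ and $K$, the pair $(v,w)$ exists on $[0,\sigma]$,
is adapted, and satisfies $\|w(t)\|_{\C^\beta}\le C(R,K)t^{-\gamma}$.

Put $h=-T^{-1}w\mathbf 1_{t<\sigma}$. As $\gamma<1/3$, the integral
$\int_0^T\|h\|_{L^2}^2\d t$ has a deterministic bound, and
$g(t)=\int_0^tP_{t-s}h(s)\d s$ belongs to $C([0,T];\C^{5/4})$. By Girsanov's
theorem, $\xi+h$ is a white noise under a probability measure
$\mathrm Q=D\,\mathrm P$ with $\mathrm E_{\mathrm Q}[D^{-2}]\le C^2$. Let
$\tilde u$ be the solution driven by $\xi+h$ and started from $y$. Its linear
part is $Z+g$. On $[0,\sigma]$,
\[
\partial_t(v+\chi w)=A(v+\chi w)+\Psi(v+\chi w)+h.
\]
Together with \eqref{binom} and uniqueness, this gives $\tilde u=u+\chi w$ on
$[0,\sigma]$. In particular, $\tilde u(T)=u(T)$ on $\{K_1\le K\}$. Therefore
\[
S_TF(x)\le\mathrm P(K_1>K)+\mathrm E_{\mathrm Q}[D^{-1}F(\tilde u(T))],
\]
and the Cauchy-Schwarz inequality gives \eqref{harnack}.
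\end{proof}

\subsection{Proof of Theorems \ref{thm:dich} and \ref{thm:erg}}

\begin{proof}[Proof of Theorem \ref{thm:dich}]
\textbf{Step 1.} Suppose $S_t(y,B)=0$. Apply \eqref{harnack} with $T\le t$ and
$F=S_{t-T}\mathbf 1_B$. It gives $S_t(x,B)\le\mathrm P(K_1>K)$ for every $K$, so
$S_t(x,B)=0$. This proves the equivalence of the transition probabilities.

By Lemma \ref{lem:return}, we can fix $R$ such that, for every $x$, the set
\[
I_x=\{t\in[1,2]:S_t(x,B_R\cup\{\dagger\})\ge1/2\}
\]
has Lebesgue measure at least $3/4$.

\textbf{Step 2.} Suppose $S_1(0,\{\dagger\})=0$. By Step 1 and the Markov
property, no solution explodes. Choose $K$ with $\mathrm P(K_1>K)\le1/2$, and
take $T,C$ from Lemma \ref{lem:couple}. If $x,y\in B_R$ and
$S_T(x,B)-S_T(y,B)>1-\epsilon$, then $S_T(y,B)<\epsilon$, and \eqref{harnack}
gives $1-\epsilon<\frac12+C\sqrt\epsilon$. This is false for small $\epsilon$.
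Hence, for such an $\epsilon>0$,
\[
\|S_T(x,\cdot)-S_T(y,\cdot)\|_{\rm TV}\le1-\epsilon,\qquad x,y\in B_R.
\]
For arbitrary $x,y$, choose $t\in I_x\cap I_y$. The distance at time $t+T$, and
therefore at time $3$, is at most $1-\epsilon/2$. Thus $S_3$ is a strict
contraction on probability measures for the total variation distance. Its unique
fixed point is invariant under every $S_t$, because $S_t$ commutes with $S_3$.
Alternative (E) follows.

\textbf{Step 3.} Suppose $p_0=S_1(0,\{\dagger\})>0$. Choose $K$ with
$\mathrm P(K_1>K)\le p_0/2$. Apply \eqref{harnack} with $x=0$ and
$F=S_{1-T}\mathbf 1_{\{\dagger\}}$. It gives
$S_1(y,\{\dagger\})\ge\epsilon:=(p_0/2C)^2$ for all $y\in B_R$. Using a time in
$I_x$, we get $S_3(x,\{\dagger\})\ge\epsilon/2$ for every $x$. Iteration gives
(X).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:erg}]
Proposition \ref{prop:apriori} excludes alternative (X).
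\end{proof}

\section{A stable self-similar solution}\label{sec:ss}

We look for a solution of \eqref{det} of the form
\begin{equation}\label{selfsim}
(1-t)^{-\Lambda}Q\big(y/\sqrt{1-t}\big),\qquad\Re\Lambda=\frac1{2m}.
\end{equation}
In the variables $s=-\log(1-t)$ and $y/\sqrt{1-t}$, and after removing the factor
$(1-t)^{-\Lambda}$, it becomes the stationary solution $Q$. Let $\mathcal S(s)$
be the real-linear flow on $L^\infty(\R^2)$ obtained by linearizing around $Q$.
The symmetries of \eqref{det} give the eigenfunctions
\begin{equation}\label{modes}
\i Q,\qquad\partial_1Q,\qquad\partial_2Q,\qquad\Lambda Q+\tfrac12y\cdot\nabla Q,
\end{equation}
with growth rates $0,\frac12,\frac12,1$. Let $\mathcal N$ be their real span.

\begin{proposition}\label{prop:ss}
If $\epsilon_0$ is small and \eqref{cond3} holds, then \eqref{det} has a solution
\eqref{selfsim} such that $Q$ is smooth, radial and nowhere zero, and
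$|\nabla^jQ|\lesssim(1+|y|)^{-j-1/m}$ for $j\le2$. Moreover, for some $C,c>0$,
\begin{equation}\label{stab}
\operatorname{dist}_{L^\infty}(\mathcal S(s)\phi,\mathcal N)
\le Ce^{-cs}\|\phi\|_{L^\infty},\qquad s\ge0.
\end{equation}
\end{proposition}

The letters introduced in the rest of this section are local to it. Put
\[
\epsilon=\frac1\mu,\qquad\delta=\frac{\mu^2}{2m},\qquad
\vartheta=\frac{\mu\Re\nu}{|\Im\nu|}.
\]
All three are at most $\epsilon_0$. A dilation of $y$ and a multiplication of $U$
by a positive constant turn \eqref{det} into
\[
\partial_tU=(1+\i\epsilon)\Delta U-\tilde\nu|U|^{2m}U,\qquad
2m\tilde\nu=\vartheta-\i/\epsilon.
\]
It suffices to treat this equation. Let $x=|y|^2/4$. On radial functions,
$\Delta=\partial_xx\partial_x$ and $\frac12y\cdot\nabla=x\partial_x$. Write
\begin{equation}\label{defF}
F=\Lambda+\frac{xQ'}Q=\frac{k+\i f/\epsilon}{2m},\qquad n=|Q|^{2m},
\end{equation}
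with $k,f$ real, $k(0)=1$ and $\omega:=f(0)$. The equation for $Q$ becomes
$F=(1+\i\epsilon)(F'+(F-\Lambda)^2/x)-\tilde\nu n$. Together with the definition
of $n$, this is the system
\begin{equation}\label{ode}
\begin{aligned}
xn'&=(k-1)n,\\
k'&=\frac{k+f-n+\vartheta n}{1+\epsilon^2}
   +\delta\,\frac{(f-\omega)^2-\epsilon^2(k-1)^2}x,\\
f'&=\frac{f-n-\epsilon^2(k+\vartheta n)}{1+\epsilon^2}
   -2\delta\epsilon^2\,\frac{(k-1)(f-\omega)}x.
\end{aligned}
\end{equation}
We first study \eqref{ode} at $\epsilon=\delta=\vartheta=0$, where it is the
profile equation of \eqref{limit}.

\subsection{The limit profile}

For $\lambda\ge0$ put
\[
\theta=\frac\lambda{1+\lambda},\qquad w=\theta(1-\theta)\le\frac14.
\]
For $c>0$, let $\rho$ solve the Volterra equation
\begin{equation}\label{volt}
\lambda\rho'=-\sigma*\rho,\qquad\sigma=w\rho,\qquad\rho(0)=c,
\end{equation}
where $*$ is convolution on $[0,\lambda]$. In the form
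$\rho'(\lambda)=-\int_0^1\sigma(\lambda s)\rho(\lambda-\lambda s)\d s$ it is
regular at zero. So it has a unique smooth solution, which depends continuously
on $c$ and exists as long as it is bounded. Put
\[
\Sigma=1-\int_0^\lambda\sigma,\qquad r=\frac\sigma\Sigma,\qquad
h=-\frac{\rho'}\rho,\qquad
g=-\frac{\sigma'}\sigma=h+\frac{\lambda-1}{\lambda(1+\lambda)}.
\]
Integration of \eqref{volt} gives $\lambda\rho=\Sigma*\rho$. Hence $\rho$ is
positive and decreasing as long as $\Sigma>0$, and
\begin{equation}\label{rh}
r'=r(r-g),\qquad h=\frac{(r\Sigma)*\rho}{\Sigma*\rho}.
\end{equation}
Thus $h(\lambda)$ is an average of the values of $r$ on $[0,\lambda]$.

As a barrier we use, with $b=4/3$, the log-concave functions
\[
\rho_+=(1+b\lambda)e^{-b\lambda},\qquad\Sigma_+=2e^{-b\lambda}-e^{-2b\lambda}.
\]
A direct computation gives $\lambda\rho_+=\Sigma_+*\rho_+$. Put
$r_+=-\Sigma_+'/\Sigma_+$, $h_+=-\rho_+'/\rho_+$ and $g_+=-\Sigma_+''/\Sigma_+'$.
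Then $r_+$ increases from $0$ to $b$, with $r_+'(0)=32/9$ and $r_+(1)>1$. By
Lemma \ref{lem:app}(i),
\begin{equation}\label{Gamma}
\Gamma:=g_+-h_+-\frac{\lambda-1}{\lambda(1+\lambda)}>0,\qquad\lambda>0.
\end{equation}

\begin{lemma}\label{lem:profile}
For some $c\in(0,32/9)$, the solution $\rho$ is global, positive, decreasing and
exponentially decaying, and $\int_0^\infty\sigma=1$. Moreover, $r\le4/3$, and the
functions $\rho/\rho_+$ and $h\wedge\frac c4$ are nondecreasing.
\end{lemma}

\begin{proof}
We shoot in $c\in(0,32/9)$. Let $L\in(0,\infty]$ be the first $\lambda>0$ at which
either $r=r_+$ (upper exit), or $\lambda\ge1$ and $r\le c/4$ (lower exit). Up to
$L$ we have $\Sigma\ge\Sigma_+>0$, so the solution continues.

\textbf{Step 1. The interval $(0,1\wedge L]$.} We have $r'(0)=c$. If $r$ increases
up to a point $\lambda\le1$, then $g\le h<r$ at that point, so $r'>0$ there by
\eqref{rh}. Hence $r'>0$ and $h<r$ on this interval. It follows that
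$\rho/c>\Sigma$, that is,
\begin{equation}\label{rlow}
r>cw\qquad\text{on }(0,1\wedge L].
\end{equation}
In particular, a lower exit can occur only at some $L>1$, with $r(L)=c/4$.

\textbf{Step 2. Comparison with the barrier.} The ratio $\Sigma/\Sigma_+$ is
nondecreasing on $[0,L]$, and $\rho/\rho_+$ is a fixed point of
\[
\mathcal K\phi(\lambda)=\int_0^\lambda\frac{\Sigma(u)}{\Sigma_+(u)}
\phi(\lambda-u)\,
\frac{\Sigma_+(u)\rho_+(\lambda-u)}{\lambda\rho_+(\lambda)}\d u.
\]
Efron's theorem \cite{Ef} states that, if $X,Y$ are independent with log-concave
densities and $\Phi$ is nondecreasing in each variable, then
$\mathrm E[\Phi(X,Y)\mid X+Y=\lambda]$ is nondecreasing in $\lambda$. Hence
$\mathcal K$ preserves nonnegative nondecreasing functions. The kernel of
$\mathcal K$ is at most $e^{b\lambda}/\lambda$. On a compact interval,
$\mathcal K$ is therefore a strict contraction for the norm
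$\sup|\phi|/(\lambda e^{M\lambda})$ when $M$ is large. Thus
$\mathcal K^jc\to\rho/\rho_+$, and this ratio is nondecreasing on $[0,L]$.

Equivalently, $h\le h_+$. By \eqref{rh} and \eqref{Gamma}, the function
$Y=\log(r/r_+)\le0$ satisfies
\begin{equation}\label{Y}
Y'\ge r_+(e^Y-1)+\Gamma\ge bY+\Gamma,\qquad Y(0)=\log(9c/32).
\end{equation}
So an upper exit is transversal. It occurs before $\lambda=1$ when $c$ is close
to $32/9$.

\textbf{Step 3. Monotonicity of $h\wedge\frac c4$ on $[0,L]$, when $L>1$.} Note
that $h(0)=0$ and $h'(0)=c/2$. Suppose that $\lambda_1\le L$ is the first point
with $h(\lambda_1)\le c/4$ and $h'(\lambda_1)\le0$. Put
$\varpi=(r-h(\lambda_1))\Sigma$. By Step 1, there is $u_0<1$ such that $\varpi<0$
on $(0,u_0)$ and $\varpi>0$ on $(u_0,L)$. By \eqref{rh},
\[
I:=\varpi*\rho=\lambda\rho\,(h-h(\lambda_1)).
\]
Since $I(\lambda_1)=0$, we have $u_0<\lambda_1$. There are two cases.

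If $h$ is strictly increasing on $[0,\lambda_1]$, then $I(\lambda_1)=0$ gives
\[
I'(\lambda_1)=c\varpi(\lambda_1)-\int_0^{\lambda_1}\varpi(u)\rho(\lambda_1-u)
\big(h(\lambda_1-u)-h(\lambda_1-u_0)\big)\d u>0.
\]
This contradicts $h'(\lambda_1)\le0$.

Otherwise $h$ increases to $c/4$ at some $\lambda_0<\lambda_1$, stays above $c/4$
on $[\lambda_0,\lambda_1]$, and $h(\lambda_1)=c/4$. Then $I(\lambda_0)=0$, so
$u_0<\lambda_0$. The ratio $\Phi(u)=\rho(\lambda_1-u)/\rho(\lambda_0-u)$ is
nondecreasing on $[0,\lambda_0]$, because $h(\lambda_1-u)\ge h(\lambda_0-u)$.
Hence
\[
I(\lambda_1)\ge\Phi(u_0)I(\lambda_0)
+\int_{\lambda_0}^{\lambda_1}\varpi(u)\rho(\lambda_1-u)\d u>0,
\]
again a contradiction. So $h'>0$ wherever $h\le c/4$.

\textbf{Step 4. A lower exit is transversal.} By \eqref{rh}, we must show
$g(L)>c/4$. This is clear if $h(L)\ge c/4$. Otherwise $h$ is increasing and below
$c/4$ on $[0,L]$.

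If $L\le1+\sqrt2$, then $g$ is increasing on $(0,L]$. The maximum of $r$ on
$[1,L]$ is attained at an interior point. There $g=r>c/4$, so $g(L)>c/4$.

If $L>1+\sqrt2$, let $u_0<1$ satisfy $r(u_0)=c/4$. Using \eqref{rh}, the bound
$\rho(L-u)\le\rho(L)e^{cu/4}$ and \eqref{rlow}, we get
\begin{align*}
L\Big(\frac c4-h(L)\Big)
&\le\int_0^{u_0}\Big(\frac c4-r\Big)\Sigma\,e^{cu/4}\d u
=\exp\Big(\int_0^{u_0}\Big(\frac c4-r\Big)\d u\Big)-1\\
&\le\exp\Big(c\Big(\frac34-\log2\Big)\Big)-1<0.23<\sqrt2-1<\frac{L-1}{L+1}.
\end{align*}
This is the required inequality.

\textbf{Step 5.} For small $c$ we have $r=cw(1+O(c))$ on $[0,2]$. Since
$w(2)<1/4$, a lower exit occurs. The sets of $c$ with an upper exit and with a
lower exit are thus nonempty. They are disjoint because $r_+(1)>c/4$, and they
are open by transversality. So $L=\infty$ for some $c$. For this $c$ we have
$c/4\le r\le4/3$ on $[1,\infty)$. Hence $\Sigma$ and $\rho=r\Sigma/w$ decay
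exponentially, and the lemma follows.
\end{proof}

Fix this $\rho$, and define
\begin{equation}\label{nkf}
n=\int_0^\infty e^{-\lambda x}\rho\d\lambda,\qquad
f=\int_0^\infty e^{-\lambda x}(1-\theta)\rho\d\lambda,\qquad
k=\int_0^\infty e^{-\lambda x}\sigma\d\lambda.
\end{equation}
Then $k(0)=1$ and $f'=f-n=k'-k$. Taking Laplace transforms in \eqref{volt} gives
$(xn)'=kn$. So \eqref{nkf} solves \eqref{ode} at $\epsilon=\delta=\vartheta=0$.

Write $\av\phi=\int_0^\infty\phi\,\sigma\d\lambda$, which is a probabilistic
average, and put $k_j=\av{\theta^j(1-\theta)}$ for $j\ge-1$. Note that
$\omega=f(0)=\av{1/\theta}=1+k_{-1}$.

\begin{lemma}\label{lem:mom}
The following hold.
\begin{enumerate}
\item[(i)] $\av{\theta(2\theta-1)}>0$.
\item[(ii)] $k_1\ge k_0/4$ and $\av{\theta^2}-\av\theta^2\ge k_1/32$.
\item[(iii)] For $d\in\{0,1\}$, the ratio
$\av{h\theta^j(1-\theta)^d}/\av{\theta^j(1-\theta)^d}$, $j\ge0$, is smallest at
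$j=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\rho/\rho_+$ is nondecreasing,
\[
\av{\theta(2\theta-1)}=\int\rho\,w^2(\lambda-1)\d\lambda
\ge\frac{\rho(1)}{\rho_+(1)}\int\rho_+w^2(\lambda-1)\d\lambda.
\]
The last integral is positive by Lemma \ref{lem:app}(ii). This proves (i).

We have $(1-\theta)\sigma\d\lambda=\rho\,\theta\d\theta$, and
$c\rho_+(1)\le\rho\le c$ for $\theta\le1/2$. As $\rho_+(1)>1/5$,
\[
4k_1-k_0=\int_0^1\rho\,\theta(4\theta-1)\d\theta
\ge\frac c{96}\big(5\rho_+(1)-1\big)>0.
\]
The decreasing function $\rho$ is a mixture of indicators of intervals
$\{\theta\le s\}$. For each of them $k_0k_2=\frac98k_1^2$, so
$k_0k_2\ge\frac98k_1^2$ by the Cauchy-Schwarz inequality. Hence
\[
\av{\theta^2}-\av\theta^2\ge\av{(1-\theta)(\theta-\av\theta)^2}
\ge k_2-\frac{k_1^2}{k_0}\ge\frac{k_1^2}{8k_0}\ge\frac{k_1}{32}.
\]

For (iii), let $\bar h_d$ be the ratio at $j=0$. Then
$\bar h_0=\int|\rho'|w\d\lambda<c/4$. By Lemma \ref{lem:profile}, $h-\bar h_0$
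changes sign once, from negative to positive. Multiplying by the decreasing
function $1-\theta$ gives $\bar h_1\le\bar h_0$. So $h-\bar h_1$ has the same sign
pattern. Multiplying $(h-\bar h_d)(1-\theta)^d$ by the increasing function
$\theta^j$ gives (iii).
\end{proof}

\subsection{Spectrum of the limit linearization}

Let $\mathcal H=L^2(\R^2,e^{-|y|^2/4}\d y)$ and
$H=-\Delta+\frac12y\cdot\nabla$. On $\mathcal H^2$, with domain $D(H)^2$,
consider
\[
\mathcal L_0(p,q)=(-Hp-\Delta q,\ -Hq+np).
\]
It preserves each angular sector, consisting of the functions
$(y_1\pm\i y_2)^d\phi(x)$ with $d\ge0$. In such a sector we expand
$\phi=\sum_j\phi_jL_j$ in the Laguerre polynomials $L_j=L_j^{(d)}(x)$. We
identify $\phi$ with its coefficient sequence in the corresponding weighted
$\ell^2$ space. The standard Laguerre identities read
\begin{equation}\label{lag}
HL_j=\Big(j+\frac d2\Big)L_j,\qquad\Delta L_j=-(j+d)L_{j-1},\qquad
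e^{-\lambda x}=(1-\theta)^{d+1}\sum_j\theta^jL_j.
\end{equation}
In particular, $\|\Delta\phi\|\le\|H\phi\|$.

Let $N_{ji}$ be the coefficient of $L_{j+1}$ in $nL_i$. The operator $N$ is
bounded, and its entries are positive by Lemma \ref{lem:app}(iii). Put
$\zeta=z+d/2$. Eliminating $q$ from $\mathcal L_0(p,q)=z(p,q)$ gives
\begin{equation}\label{eig}
D_j(\zeta)p_j=(Np)_j,\qquad D_j(\zeta)=\frac{(\zeta+j)(\zeta+j+1)}{j+1+d},\qquad
j\ge0.
\end{equation}

We use the following consequence of the Krein-Rutman theorem. Let $M$ be a
compact operator on this $\ell^2$ space with nonnegative entries. If some
$\phi\in\ell^2$ with positive entries satisfies $(M\phi)_j<\phi_j$ for all $j$,
then the spectral radius of $M$ is less than $1$. Indeed, if the spectral radius
is positive, pair the inequality with a nonnegative eigenvector of $M^*$ for that
eigenvalue. Our operators will be compact because $D_j\to\infty$.

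For $d=0$ we take $\phi=k$. For $d\ge1$ we take
$\phi=-n'/n=\int_0^\infty e^{-\lambda x}\Sigma\d\lambda$. In the first case
$n\phi=(xn)'$ is the Laplace transform of $-\lambda\rho'$. In the second,
$n\phi$ is the Laplace transform of $\lambda\rho$. By \eqref{lag} and an
integration by parts,
\begin{align}
d=0:&\quad\phi_j=k_j,\qquad
(N\phi)_j=\int|\rho'|\theta^{j+2}\d\lambda=(j+2)k_j,\label{phi0}\\
d\ge1:&\quad\phi_j=\int_0^1\Sigma\,\theta^j(1-\theta)^{d-1}\d\theta,\qquad
(N\phi)_j=\av{\theta^{j+1}(1-\theta)^{d-1}}.\label{phi1}
\end{align}
For $d=1$ this gives $\phi_j=\av{\theta^{j+1}}/(j+1)$. Thus $\phi$ solves
\eqref{eig} with $\zeta=1$ when $d=0$ or $d=1$.

\begin{lemma}\label{lem:high}
If $d\ge2$ and $\Re z\ge0$, then \eqref{eig} has only the zero solution.
\end{lemma}

\begin{proof}
We have $|D_j(\zeta)|\ge D_j(d/2)$. So it suffices to show that
$D_j(d/2)\phi_j>(N\phi)_j$ for all $j$. Integrating by parts in \eqref{phi1},
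\[
(j+1+d)\big(D_j(d/2)\phi_j-(N\phi)_j\big)
=\int_0^1\Sigma\,\theta^j(1-\theta)^{d-2}(a_1\theta-a_0)\d\theta,
\]
where $a_1=jd+\frac34d^2+\frac12d$ and $a_0=j+1-\frac14d(d-2)\le j+1$.

For $d=2$, the integral equals
$\av{\theta^{j+1}(2\theta-1)}\ge2^{-j}\av{\theta(2\theta-1)}$. This is positive
by Lemma \ref{lem:mom}(i).

For $d\ge3$, integrate the derivative of $\theta^{j+1}(1-\theta)^{d+1}\Sigma$.
Since $\mathrm d\Sigma/\mathrm d\theta=-r\Sigma/(1-\theta)^2$ and $r\le4/3$,
\begin{align*}
0&=\int_0^1\Sigma\,\theta^j(1-\theta)^{d-1}
\big((j+1)(1-\theta)^2-(d+1)\theta(1-\theta)-r\theta\big)\d\theta\\
&\ge\int_0^1\Sigma\,\theta^j(1-\theta)^{d-1}
\big(j+1-(2j+d+\tfrac{13}3)\theta\big)\d\theta.
\end{align*}
So the mean of $\theta$ for the weight $\Sigma\theta^j(1-\theta)^{d-1}$ is at
least $(j+1)/(2j+d+\frac{13}3)$. Dividing the weight by $1-\theta$ can only
increase this mean. Since $a_1>2j+d+\frac{13}3$, the mean exceeds $a_0/a_1$.
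\end{proof}

For $d=0,1$ we must remove the known eigenvector. Put
\[
N'_{ji}=N_{ji}-\frac{N_{j0}N_{0i}}{N_{00}}.
\]
Row $0$ and column $0$ of $N'$ vanish.

\begin{lemma}\label{lem:schur}
For $d\in\{0,1\}$, all entries of $N'$ are nonnegative.
\end{lemma}

\begin{proof}
Put $l_j=L_j/L_j(0)$ and $G(J,i)=\int_0^\infty n\,l_Jl_i\,x^de^{-x}\d x$. This
kernel is positive and symmetric, and $N_{ji}=L_i(0)G(j+1,i)$. We must show that
\begin{equation}\label{minor}
\frac{G(J,i)}{G(J,0)}\ge\frac{G(1,i)}{G(1,0)},\qquad J,i\ge1.
\end{equation}

We have $xn=c-\int|\rho'|e^{-\lambda x}\d\lambda$. By orthogonality and Lemma
\ref{lem:app}(iii), $\int xn\,l_Jl_i\,x^de^{-x}\d x\le0$ for $J\ne i$. The
recurrence $xl_J=(J+d+1)(l_J-l_{J+1})+J(l_J-l_{J-1})$ then gives
\[
(J+d+1)\big(G(J+1,i)-G(J,i)\big)\ge J\big(G(J,i)-G(J-1,i)\big),\qquad J\ne i.
\]
Starting from $J=0$, we see that $G(\cdot,i)$ is nondecreasing on $J\le i$. It is
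nonincreasing on $J\ge i$. Indeed, one positive increment there would make all
later increments positive, whereas $G(J,i)\to0$ as $J\to\infty$.

Since $l_1=1-x/(d+1)$, formula \eqref{lag} gives, for $J\ge1$,
\[
\frac{G(J,1)}{G(J,0)}=1+\frac{\av{h\theta^{J-1}(1-\theta)^d}}
{(d+1)\av{\theta^{J-1}(1-\theta)^d}}.
\]
So the case $i=1$ of \eqref{minor} is Lemma \ref{lem:mom}(iii). The case
$1\le i\le J$ follows from it, because $G(J,i)\ge G(J,1)$ and $G(1,i)\le G(1,1)$.
If $i>J$, then $G(J,i)\ge G(1,i)$ and $G(J,0)\le G(1,0)$.
\end{proof}

\begin{lemma}\label{lem:low}
Let $d\in\{0,1\}$, $\Re z\ge0$ and $\kappa\in\mathbb C$. Suppose that
$\psi\in\ell^2$ satisfies $(N\psi)_0=0$ and
\begin{equation}\label{quot}
D_j(\zeta)\psi_j-(N\psi)_j=\kappa\,\frac{\zeta+2j+2}{j+1+d}\,\phi_j,\qquad j\ge0.
\end{equation}
Then $\kappa=0$ and $\psi=0$.
\end{lemma}

\begin{proof}
Put $\zeta_0=0$ if $d=0$ and $\zeta_0=9/20$ if $d=1$. For $i,j\ge1$ define
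\[
A_j=j+\zeta_0,\qquad B_{ji}=(j+1+d)\frac{N'_{ji}\phi_i}{\phi_j}\ge0,\qquad
B_j=\sum_iB_{ji},\qquad e_j=A_j(A_j+1)-B_j.
\]

\textbf{Step 1. We show that $e_j\ge1/8$ if $d=0$, and $e_j>0$ if $d=1$.} For
$d=0$ we have $N_{j0}=\av{\theta^j}$. So \eqref{phi0} gives
\begin{equation}\label{N0}
(N'\phi)_j=(j+2)k_j-2k_0\av{\theta^j}\ge0,\qquad
e_j=2(j+1)\Big(\frac{k_0\av{\theta^j}}{k_j}-1\Big).
\end{equation}
The ratio $k_j/\av{\theta^j}=1-\av{\theta^{j+1}}/\av{\theta^j}$ decreases in $j$.
Hence $e_j\ge e_1=4(\av{\theta^2}-\av\theta^2)/k_1\ge1/8$ by Lemma
\ref{lem:mom}(ii).

For $d=1$ we have $N_{j0}=k_j$. So \eqref{phi1} gives
\[
B_j=(j+1)\Big(j+2-\frac{(j+2)k_j}{\av{\theta^{j+1}}}\cdot\frac{\av\theta}{k_0}
\Big).
\]
The identity $\int|\rho'|\theta^{j+2}\d\lambda=(j+2)k_j$ holds for $j\ge-1$. It
implies $(j+2)k_j-(j+3)k_{j+1}=\av{h\theta^{j+1}}$, and in particular
$\av h=k_{-1}-2k_0$. By Lemma \ref{lem:mom}(iii) and the inequality in
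\eqref{N0},
\[
(j+2)k_j\ge(\av h+2k_0)\av{\theta^{j+1}}=k_{-1}\av{\theta^{j+1}}.
\]
The radial Laguerre coefficients of $n$ are $\av{\theta^{j-1}}$, that is,
$\omega,1,\av\theta,\dots$ Using $(xn)'=kn$ and Parseval's identity,
\[
\omega-1=\int_0^\infty xne^{-x}\d x=\int_0^\infty nke^{-x}\d x\ge\omega k_0+k_1.
\]
Since $\av\theta=1-k_0$, this says $k_{-1}\av\theta\ge k_0+k_1\ge\frac54k_0$.
Therefore $B_j\le(j+1)(j+\frac34)<(j+\frac9{20})(j+\frac{29}{20})$ for $j\ge1$.

\textbf{Step 2.} Since $(N\psi)_0=0$, we may replace $N$ by $N'$ in
\eqref{quot}. We have $|D_j(\zeta)|\ge D_j(\zeta_0)$. By Step 1, the operator
$(D_j(\zeta)^{-1}N'_{ji})_{i,j\ge1}$ has spectral radius less than $1$. If
$\kappa=0$, then $\psi_j=0$ for $j\ge1$, and $(N\psi)_0=0$ gives $\psi_0=0$.

It remains to exclude $\kappa=1$. Put $X_j=\psi_j/\phi_j$. Row $0$ of
\eqref{quot} shows that $\zeta\ne0$ and $X_0=\frac{\zeta+2}{\zeta(\zeta+1)}$. Put
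$s=\zeta-\zeta_0\ne0$ and $Y_j=1-sX_j$. The other rows become
\begin{equation}\label{Yeq}
(s+A_j)(s+A_j+1)Y_j=e_j-(1-\zeta_0)s+\sum_{i\ge1}B_{ji}Y_i.
\end{equation}
By the spectral radius bound, the iteration of \eqref{Yeq} from $Y=0$ converges
coordinatewise to the solution. The Cauchy-Schwarz inequality gives
\[
|s+A_j||s+A_j+1|\ge A_j(A_j+1)+(2A_j+1)\Re s+|s|^2.
\]
So the iteration preserves the bound $\sup_j|Y_j|\le\mathcal Y$, provided that
\begin{equation}\label{ball}
e_j+(1-\zeta_0)|s|\le\mathcal Y\big(e_j+(2A_j+1)\Re s+|s|^2\big),\qquad j\ge1.
\end{equation}

For $d=0$, \eqref{ball} holds with $\mathcal Y=2$, because
$|s|\le\frac18+2|s|^2$. Thus $\Re(sX_j)\ge-1$ for $j\ge1$, while
$\Re(sX_0)=1+\Re\frac1{\zeta+1}>1$. By \eqref{phi0},
$N_{00}\phi_0=k_0=\sum_{i\ge1}N_{0i}\phi_i$. Hence $\Re(s(N\psi)_0)>0$, a
contradiction.

For $d=1$ we have $\Re s\ge0.05$ and $2A_j+1\ge3.9$. So \eqref{ball} holds with
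$\mathcal Y=1$, because $0.55|s|\le0.195+|s|^2$. Thus $\Re(sX_j)\ge0$ for
$j\ge1$. Moreover, $sX_0=1-0.9/\zeta+1.45/(\zeta+1)$. At $\zeta=\frac12+\i t$ its
real part is
\[
\frac{t^4+4.225\,t^2+0.09375}{(t^2+0.25)(t^2+2.25)}>0.
\]
By the minimum principle, $\Re(sX_0)>0$ on $\Re\zeta\ge\frac12$. Again
$\Re(s(N\psi)_0)>0$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:spec}
The eigenvalues of $\mathcal L_0$ in $\Re z\ge0$ are $0$, $\frac12$ and $1$, with
algebraic multiplicities $1$, $2$ and $1$. If $(p,q)\in D(H)^2$ is radial and
$\mathcal L_0(p,q)=(0,\kappa)$ for a constant $\kappa$, then $p=0$ and
$\kappa=0$.
\end{proposition}

\begin{proof}
If $p=0$ in an eigenfunction, then $(z+H)q=0$. For $\Re z\ge0$ this leaves only
the eigenfunction $(0,1)$ with $z=0$. By Lemma \ref{lem:high}, it remains to
consider $d\in\{0,1\}$.

Write a solution of \eqref{eig} as $p=\kappa'\phi+\psi$ with $(N\psi)_0=0$. Since
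\[
D_j(\zeta)-D_j(1)=(\zeta-1)\frac{\zeta+2j+2}{j+1+d},
\]
$\psi$ solves \eqref{quot} with $\kappa=\kappa'(1-\zeta)$. By Lemma
\ref{lem:low}, either $p=0$, or $\zeta=1$ and $p$ is a multiple of $\phi$.
Eliminating $q$ from a Jordan chain at $\zeta=1$ gives \eqref{quot} with
$\kappa\ne0$, after subtracting a multiple of $\phi$. This is impossible. So
$z=1$ is simple in the radial sector, and $z=\frac12$ is simple in each of the
two sectors with $d=1$.

Finally, if $\mathcal L_0(p,q)=(0,\kappa)$ with $(p,q)$ radial, then $p$ solves
\eqref{eig} with $\zeta=0$. Hence $p=0$, and $-Hq=\kappa$ forces $\kappa=0$. In
particular, $z=0$ is simple.
\end{proof}

\subsection{Proof of Proposition \ref{prop:ss}: Stability}

\begin{proof}
\textbf{Step 1. The profile.} Let $\mathcal Y_0$ be the space of continuous real
functions on $[0,\infty)$ with norm $\sup(1+x)|\cdot|$. Let $\mathcal Y_1$ consist
of those functions in $\mathcal Y_0$ whose derivative also lies in
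$\mathcal Y_0$. Our unknowns are $n(0)>0$ and $k,f\in\mathcal Y_1$ with $k(0)=1$.
Put
\begin{equation}\label{nformula}
n(x)=n(0)\exp\int_0^x\frac{k(s)-1}s\d s.
\end{equation}
The last two equations of \eqref{ode} then define a smooth map into
$\mathcal Y_0^2$, which is also smooth in $(\epsilon,\delta,\vartheta)$.

We compute its derivative at \eqref{nkf} and zero parameters. Denote variations
by dots, and put $p=\dot n/n=\dot n(0)/n(0)+\int_0^x\dot k(s)\d s/s$. The
derivative is
\[
(\dot k'-\dot k-\dot f+np,\ \dot f'-\dot f+np).
\]
Without the terms $np$, this is an isomorphism from $\mathcal Y_1^2$ to
$\mathcal Y_0^2$. The map $(\dot n(0),\dot k)\mapsto np$ is compact into
$\mathcal Y_0$, by the Arzel\`a-Ascoli theorem and the uniform convergence of the
integral at infinity. We have one extra unknown, $\dot n(0)$, and one constraint,
$\dot k(0)=0$. So the derivative is Fredholm of index zero.

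For an element of its kernel, put $q=\int_0^x(\dot f(s)-\dot f(0))\d s/s$. Then
$(p,q)\in D(H)^2$ and $\mathcal L_0(p,q)=(0,\dot f(0))$. By Proposition
\ref{prop:spec}, $p=0$. Hence $\dot n(0)=0$ and $\dot k=0$. Also
$\dot f'=\dot f$, so $\dot f=0$.

The implicit function theorem now solves \eqref{ode} for small parameters, and
the solution is close to \eqref{nkf}. Define $\Lambda=F(0)$ and $Q$ by
\eqref{defF}, with $Q(0)=n(0)^{1/(2m)}$. By \eqref{nformula}, $n$ is comparable
to $(1+x)^{-1}$. As $F$ and $(1+x)F'$ are bounded, the stated bounds on $Q$ and
its derivatives follow. Elliptic regularity gives smoothness.

\textbf{Step 2. Decay in the Gaussian space.} Write a solution of the linearized
equation as $\phi=Q\psi$. Then
\[
\partial_s\psi=(1+\i\epsilon)\Big(\Delta\psi+2\frac{\nabla Q}Q\cdot\nabla\psi\Big)
-\frac12y\cdot\nabla\psi-2m\tilde\nu\,n\Re\psi.
\]
Set $2m\psi=p+\i q/\epsilon$ with $p,q$ real. We have
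$2m\nabla Q/Q=W_1+\i W_2/\epsilon$, where the real vector fields
$W_1=(k-1)y/(2x)$ and $W_2=(f-\omega)y/(2x)$ are uniformly bounded. Hence
$\partial_s(p,q)=\mathcal L(p,q)$, where
\[
\mathcal L(p,q)=\big(-Hp-\Delta q-\vartheta np,\ -Hq+np+\epsilon^2\Delta p\big)
+\mathcal R(\nabla p,\nabla q),
\]
and $\mathcal R$ is a matrix of functions of size $O(\delta)$ in $L^\infty$. Thus
$\mathcal L-\mathcal L_0$ tends to zero as an operator from $D(H)^2$ to
$\mathcal H^2$ when the parameters tend to zero.

The principal part of $\mathcal L_0$ is triangular. Its resolvent has diagonal
entries $(z+H)^{-1}$ and one off-diagonal entry $-(z+H)^{-1}\Delta(z+H)^{-1}$.
Since $\|\Delta\phi\|\le\|H\phi\|$, the operator $\mathcal L_0$ has compact
resolvent, and
\[
|z|\,\|(z-\mathcal L_0)^{-1}\|+\|H(z-\mathcal L_0)^{-1}\|\lesssim1
\qquad\text{for large }|z|,\ |\arg z|\le3\pi/4.
\]
By Proposition \ref{prop:spec}, there is $c_1>0$ such that $0,\frac12,1$ are its
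only eigenvalues in $\Re z\ge-c_1$. A Neumann series shows that, for small
parameters, $\mathcal L$ satisfies the same resolvent bounds. It also shows that
the spectrum of $\mathcal L$ in $\Re z\ge-c_1$ has total multiplicity four. The
functions \eqref{modes}, divided by $Q$, account for all four. So $\mathcal L$
generates an analytic semigroup, which decays like $e^{-c_1s}$ on the
complementary spectral subspace.

\textbf{Step 3. Decay in $L^\infty$.} Fix the parameters and let
$\phi_0\in L^\infty$. Since $1/Q$ and its derivatives grow at most polynomially,
$\mathcal S(s)\phi_0/Q$ is the semigroup solution from Step 2. Subtracting its
spectral projection, we find $\chi\in\mathcal N$ with
$\|\chi\|_{L^\infty}\lesssim\|\phi_0\|_{L^\infty}$ such that
$\phi(s)=\mathcal S(s)(\phi_0-\chi)$ satisfies, for every $R$,
\[
\|\phi(s)\|_{L^2(|y|<R)}\le C_Re^{-c_1s}\|\phi_0\|_{L^\infty}.
\]
The potential in the equation for $\phi$ is $O(n)$. Without it, the flow is
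\[
\phi\mapsto e^{-\Lambda s}\big(e^{(1-e^{-s})(1+\i\epsilon)\Delta}\phi\big)
(e^{-s/2}\,\cdot).
\]
Split the potential at $|y|=R$. Duhamel's formula gives
\begin{multline*}
\|\phi(s)\|_{L^\infty}\le Ce^{-\frac s{2m}}\|\phi_0\|_{L^\infty}\\
+C\int_0^se^{-\frac{s-s'}{2m}}\Big(\sup_{|y|>R}n\cdot\|\phi(s')\|_{L^\infty}
+\frac{\|\phi(s')\|_{L^2(|y|<R)}}{\sqrt{1-e^{s'-s}}}\Big)\d s'.
\end{multline*}
Choose $R$ with $C\sup_{|y|>R}n\le\frac1{4m}$. Gronwall's inequality shows that
$\phi(s)$ decays exponentially in $L^\infty$. Since $\mathcal N$ is invariant,
\eqref{stab} follows.
\end{proof}

\section{Explosion}\label{sec:expl}

Assume \eqref{cond3}, and let $Q$ be given by Proposition \ref{prop:ss}.

\subsection{One step of concentration}

\begin{lemma}\label{lem:step}
There are $t_1\in(0,1)$, $\varrho>0$ and $R\ge1$ such that
$r_0:=\sqrt{1-t_1}\le1/4$ and the following holds for solutions $U$ of
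\eqref{det}.
\begin{enumerate}
\item[(i)] If $\|U(0)-Q\|_{L^\infty}\le\varrho$, then $|U|\le R$ on $[0,t_1]$.
Moreover, for some $\varphi_1\in\R$, $|y_1|\le1$ and $r\in[r_0/2,2r_0]$,
\[
\|e^{\i\varphi_1}r^{1/m}U(t_1,y_1+r\,\cdot)-Q\|_{L^\infty}\le\varrho/2.
\]
\item[(ii)] If $\|U(0)\|_{L^\infty}\le2\varrho$, then $|U|\le R$ on $[0,t_1]$,
and $(2r_0)^{1/m}\|U(t_1)\|_{L^\infty}\le\varrho/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first choose $s_1=-\log(1-t_1)$ large and then $\varrho$ small. On the fixed
interval $[0,t_1]$, solutions depend smoothly on their data in $L^\infty$. So in
case (i), $U$ exists and stays close to \eqref{selfsim}, and \eqref{stab} gives
\[
(1-t_1)^\Lambda U(t_1,r_0\,\cdot)=Q+\chi+E.
\]
Here $\chi\in\mathcal N$, $\|\chi\|_{L^\infty}\le C(s_1)\varrho$, and
$\|E\|_{L^\infty}\le Ce^{-cs_1}\varrho+C(s_1)\varrho^2$.

Consider the transformations
$\mathcal T\phi=e^{\i\varphi}\lambda^{1/m}\phi(y'+\lambda\,\cdot)$ near the
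identity. By the bounds on $\nabla^jQ$, the orbit of $Q$ is a $C^2$ manifold in
$L^\infty$ with tangent space $\mathcal N$. So there is $\mathcal T$, whose
parameters are within $C(s_1)\varrho$ of those of the identity, such that
$\|Q+\chi-\mathcal TQ\|_{L^\infty}\le C(s_1)\varrho^2$. Applying
$\mathcal T^{-1}$, whose norm is at most $2$, proves (i).

Let $C_0=\sup_t\|e^{ta\Delta}\|_{L^\infty\to L^\infty}<\infty$. In case (ii),
$|U|\le3C_0\varrho$ on $[0,1]$ when $\varrho$ is small. It suffices to take $s_1$
so large that $3C_0(2r_0)^{1/m}\le1/2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:expl}: Explosion}

\begin{proof}
Fix $K$ with $\mathrm P(K_1\le K)>0$, and work on this event. Call $(t,\ell)$
\emph{good} if $t<T^*$ and, for some $x_0$ and $\varphi$,
\[
\big|e^{\i\varphi}\ell^{1/m}v(t,x_0+\ell y)-Q(y)\big|\le\varrho
\qquad\text{for all }y\in\square_\ell:=[-\pi/\ell,\pi/\ell]^2.
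\]

\textbf{Step 1.} We claim that if $(t,\ell)$ is good, $t+\ell^2\le1$, and $\ell$
is small in terms of $K$, then $(t+t_1\ell^2,\ell')$ is good for some
$\ell'\le\ell/2$. Below, $o(1)$ tends to zero with $\ell$, uniformly on our event.

Put $V(s,y)=e^{\i\varphi}\ell^{1/m}v(t+\ell^2s,x_0+\ell y)$. This function is
periodic for the lattice $\mathbb L=(2\pi/\ell)\mathbb Z^2$. By Lemma
\ref{lem:scale}, it is an $o(1)$-solution as long as $s\le t_1$ and
$|V|\le R+1$. On this time interval we apply Lemma \ref{lem:local} in two ways.

First let $|y_0|\le\ell^{-1/2}$. Let $U$ solve \eqref{det} with initial datum
equal to $V(0)$ on $\square_\ell$ and to $Q$ elsewhere. Lemma \ref{lem:step}(i)
applies to $U$, and $|V-U|(s,y_0)=o(1)$.

Next let $\operatorname{dist}(y_0,\mathbb L)>\ell^{-1/2}$. Since $Q$ vanishes at
infinity, $|V(0)|\le2\varrho$ on the ball of radius $\frac12\ell^{-1/2}$ around
$y_0$. Let $U'$ solve \eqref{det} with initial datum equal to $V(0)$ on this ball
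and to zero elsewhere. Lemma \ref{lem:step}(ii) applies to $U'$, and
$|V-U'|(s,y_0)=o(1)$.

By periodicity, these two cases give $|V|\le R+o(1)$ everywhere. By continuity,
$V$ exists on $[0,t_1]$ and both comparisons hold at $s=t_1$. Take
$\varphi_1,y_1,r$ from Lemma \ref{lem:step}(i) for $U$, and put
$\ell'=r\ell\le\ell/2$. For $y\in\square_{\ell'}$, the point $y_0=y_1+ry$ belongs
to one of the two cases. In the second case, $Q(y)=o(1)$. In both cases,
\[
|e^{\i\varphi_1}r^{1/m}V(t_1,y_1+ry)-Q(y)|\le\varrho/2+o(1)\le\varrho.
\]
This proves the claim.

\textbf{Step 2.} Let $\ell_0\le1/2$ be small. Let $v_0$ be the smooth periodic
function obtained by cutting off $\ell_0^{-1/m}Q(x/\ell_0)$ inside
$(-\pi,\pi)^2$, with a fixed cutoff equal to $1$ near the origin. If $v(0)=v_0$,
then $(0,\ell_0)$ is good. Step 1 produces good pairs $(t^{(j)},\ell_j)$ with
$\ell_j\le2^{-j}\ell_0$ and $t^{(j)}\le2\ell_0^2$. We may assume
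$\varrho<|Q(0)|/2$. Then $\|v(t^{(j)})\|_{L^\infty}\gtrsim\ell_j^{-1/m}\to\infty$,
so $T^*\le2\ell_0^2\le1$ on $\{K_1\le K\}$.

The initial datum $u_0=Z(0)+v_0$ is independent of the noise after time zero. By
the Markov property,
\[
\mathrm E\big[S_1(Z(0)+v_0,\{\dagger\})\big]\ge\mathrm P(K_1\le K)>0.
\]
Hence some deterministic initial datum explodes with positive probability. This
excludes (E), and Theorem \ref{thm:dich} gives (X).
\end{proof}

\appendix
\section{Some calculations}\label{app}

\begin{lemma}\label{lem:app}
With the notation of Section \ref{sec:ss}, the following hold.
\begin{enumerate}
\item[(i)] $\Gamma(\lambda)>0$ for $\lambda>0$.
\item[(ii)] $\int_0^\infty\rho_+w^2(\lambda-1)\d\lambda>0$.
\item[(iii)] $\int_0^\infty e^{-\lambda x}L_iL_j\,x^de^{-x}\d x>0$ for all
$\lambda>0$ and $i,j\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Put $s=b\lambda$. Using $e^s-1\ge s+s^2/2+s^3/6$, we get
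\begin{align*}
\frac\Gamma b&=\frac1s-\frac1{e^s-1}+\frac1{1+s}-\frac6{4+3s}\\
&\ge\frac{3+s}{6+3s+s^2}-\frac{2+3s}{(1+s)(4+3s)}
=\frac{s+5s^2}{(6+3s+s^2)(1+s)(4+3s)}.
\end{align*}

(ii) Since $\rho_+\le1$, the negative part of the integral is at most
\[
\int_0^1w^2(1-\lambda)\d\lambda=\frac{17}{24}-\log2<0.0152.
\]
The function
$J(\lambda)=e^{-4\lambda/3}(\lambda^2+\frac54\lambda+\frac3{16})$ satisfies
$J'=-(\lambda-1)\rho_+$. We have $J(1)-J(2)>0.177$ and $J(2)-J(3)>0.227$. Also
$w\ge2/9$ on $[1,2]$ and $w\ge3/16$ on $[2,3]$. So the positive part exceeds
$\frac4{81}\cdot0.177+\frac9{256}\cdot0.227>0.0167$.

(iii) This classical fact follows from the generating function of the Laguerre
polynomials. The integral is the coefficient of $s^it^j$ in
\[
d!\,\Big((1+\lambda)(1-\theta s)(1-\theta t)-\frac{st}{1+\lambda}\Big)^{-d-1}.
\]
Expanding in powers of $st/((1+\lambda)^2(1-\theta s)(1-\theta t))$ shows that
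all coefficients are positive.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ATW} M. Arnaudon, A. Thalmaier and F.-Y. Wang, Harnack inequality and
heat kernel estimates on manifolds with curvature unbounded below,
\emph{Bull. Sci. Math.} 130 (2006).

\bibitem{CCL} H. Chen, Y. Chen and Y. Liu, Ergodicity for Ginzburg-Landau
equation with complex-valued space-time white noise on two-dimensional torus,
arXiv:2408.11568.

\bibitem{CHNW} J. Chen, T. Y. Hou, V. T. Nguyen and Y. Wang, On the stability of
blowup solutions to the complex Ginzburg-Landau equation in $\R^d$,
arXiv:2407.15812.

\bibitem{CG} I. Chevyrev and M. Gubinelli, Large field problem in coercive
singular PDEs, arXiv:2510.20716.

\bibitem{DD} G. Da Prato and A. Debussche, Strong solutions to the stochastic
quantization equations, \emph{Ann. Probab.} 31 (2003).

\bibitem{DF} J. Dahne and J.-L. Figueras, Self-similar singular solutions to the
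nonlinear Schr\"odinger and the complex Ginzburg-Landau equations,
arXiv:2410.05480.

\bibitem{DS} J. Dahne and V. \v Sver\'ak, Non-uniqueness for the complex
Ginzburg-Landau equation, arXiv:2609.08985.

\bibitem{DGL} C. R. Doering, J. D. Gibbon and C. D. Levermore, Weak and strong
solutions of the complex Ginzburg-Landau equation, \emph{Physica D} 71 (1994).

\bibitem{Ef} B. Efron, Increasing properties of P\'olya frequency functions,
\emph{Ann. Math. Statist.} 36 (1965).

\bibitem{GV} J. Ginibre and G. Velo, The Cauchy problem in local spaces for the
complex Ginzburg-Landau equation. I. Compactness methods, \emph{Physica D} 95
(1996).

\bibitem{HM} M. Hairer and J. Mattingly, The strong Feller property for singular
stochastic PDEs, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 54 (2018).

\bibitem{MZ} N. Masmoudi and H. Zaag, Blow-up profile for the complex
Ginzburg-Landau equation, \emph{J. Funct. Anal.} 255 (2008).

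\bibitem{Ma} T. Matsuda, Global well-posedness of the two-dimensional stochastic
complex Ginzburg-Landau equation with cubic nonlinearity, arXiv:2003.01569.

\bibitem{MS} S. Montgomery-Smith, Finite time blow up for a Navier-Stokes like
equation, \emph{Proc. Amer. Math. Soc.} 129 (2001).

\bibitem{OAI} OpenAI, Stable self-similar blowup for a supercritical defocusing
Schr\"odinger equation on the torus, preprint, github.com/openai/math, 2026.

\bibitem{PS} P. Plech\'a\v c and V. \v Sver\'ak, On self-similar singular
solutions of the complex Ginzburg-Landau equation, \emph{Comm. Pure Appl. Math.}
54 (2001).

\bibitem{PQS} P. Pol\'a\v cik, P. Quittner and P. Souplet, Singularity and decay
estimates in superlinear problems via Liouville-type theorems. Part II:
parabolic equations, \emph{Indiana Univ. Math. J.} 56 (2007).

\bibitem{RZ} T. Robert and Y. Zine, Stochastic complex Ginzburg-Landau equation
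on compact surfaces, arXiv:2502.21128.

\bibitem{Tr} W. J. Trenberth, Global well-posedness for the two-dimensional
stochastic complex Ginzburg-Landau equation, arXiv:1911.09246.

\bibitem{TW} P. Tsatsoulis and H. Weber, Spectral gap for the stochastic
quantization equation on the 2-dimensional torus, \emph{Ann. Inst. H. Poincar\'e
Probab. Statist.} 54 (2018).

\bibitem{Y} M. Yamazato, On strongly unimodal infinitely divisible
distributions, \emph{Ann. Probab.} 10 (1982).

\end{thebibliography}

\end{document}
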